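\documentclass[twoside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{examples}[theorem]{\sc Examples}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{}
\def\Y{\mathcal{Y}}
\def\Z{\mathcal{Z}}
\def\B{\mathfrak{B}}
\def\T{\mathcal{T}}
\def\A{\mathcal{A}}
\def\G{\mathbb{G}}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\one{\mathbf{1}}
\def\ot{\otimes}
\def\Id{\mathrm{Id}}
\def\Hom{\mathrm{Hom}}
\def\supp{\operatorname{supp}}
\def\low{\mathrm{low}}
\def\bs{\overline{\sigma}}
\def\bG{\overline{\Gamma}}

\begin{document}
\title{Wedge Products and Hurwitz Curves in Braided Fusion Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
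\begin{abstract}
Let $A$ be a finite dimensional Hopf or coquasi-Hopf algebra whose coradical $D$ is a subalgebra. The quotient $(D\wedge_A D)/D$ determines an object of a braided fusion category, and the Nichols algebra of this object is finite. We prove that such finiteness has an arithmetic consequence: in a weakly group-theoretical category, all the Hurwitz curves attached to the support of the object have genus at most one. The proof combines the theorem of Faltings with a symmetry of the action of $\mathrm{Gal}(\Qb/\Q)$ on finite braided tensor categories. We deduce that, for all but finitely many finite simple groups $S$, every pointed finite tensor category with group $S$ is semisimple, whatever its associator. A similar statement holds for Hopf algebras whose coradical is Morita equivalent to a twisted group algebra of $S$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be a finite dimensional Hopf algebra whose coradical $D$ is a Hopf subalgebra. The graded coalgebra of $A$ embeds in the cotensor coalgebra of $(D\wedge_A D)/D$. The hereditary situation, where a coalgebra fills the whole cotensor coalgebra, is described in \cite{Ar}. The classification of finite dimensional Hopf algebras leads to the opposite question: which bicomodules $(D\wedge_A D)/D$ can occur? The coinvariants of this bicomodule form a Yetter--Drinfeld module $V$ over $D$, and the Nichols algebra $\B(V)$ has to be finite dimensional \cite{AS}. The same reduction applies to coquasi-Hopf algebras \cite{AP}, hence to pointed finite tensor categories. In both cases $V$ lies in a braided fusion category.

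When $D$ is a group algebra, much is known. Pairs of simple modules are treated in \cite{HV} and solvable groups in \cite{AHV}. Simple groups have been studied class by class, see \cite{AFGV,ACG,AC}, and the transpositions in $\mathbb{S}_n$, $n\geq 6$, were recently excluded in \cite{FK}. These methods use reflections of subracks or reduction modulo a prime. In the presence of a $3$-cocycle there are results for abelian groups \cite{AG} and for pairs of simple modules \cite{Li}. To our knowledge, no general obstruction was available for simple objects over non-solvable groups with a non-trivial $3$-cocycle, or over more general semisimple Hopf algebras.

The main aim of this paper is to prove Theorem \ref{teo: genus}, which provides such an obstruction in every weakly group-theoretical braided fusion category. The support of a simple object $V$ is a conjugacy class $X$ of a finite group $G$, and the braid orbits on $X\times X\times G$ define finitely many algebraic curves. We show that $\B(V)$ is infinite as soon as one of these curves has genus at least two. This condition depends on $X$ alone. Using the classification of finite simple groups, we then prove in Theorem \ref{teo: collapse} that, apart from finitely many simple groups, no non-trivial conjugacy class of a simple group can be involved in the support. The consequences for Hopf algebras and tensor categories are Corollaries \ref{coro: pointed} and \ref{coro: Hopf}. We do not reach a complete classification: the finite set of exceptions is not made explicit, and classes of outer automorphisms are not treated in general.

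The idea is the following. By Drinfeld \cite{Dr}, an element $\sigma$ of the absolute Galois group twists the constraints of a braided category. If the objects have duals, then twisting by $\sigma$ and by its conjugate under complex conjugation give equivalent categories, through the identity functor (Theorem \ref{teo: Galois}). When $\B(V)$ is finite, its Verma modules have duals, and their degree two parts contain the homology of the curves above. The resulting symmetry of this homology is impossible in genus at least two.

Several ingredients have precedents. The realization of singular vectors by twisted homology goes back to \cite{SV}. Nichols algebras are related to Hurwitz spaces in \cite{ETW,KS}, to Frobenius traces in \cite{SW}, and to braid orbits on triples in \cite{HLV}. Theorem \ref{teo: Galois} is a profinite relative of the twist equivalence of associators in \cite{LM}. Estimating a genus through fixed points is the method of \cite{GT}. The arithmetic lemma and the group theory are collected in two appendices.
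\medskip

\textbf{Notations.} The ground field is $\mathbb{C}$. Braided fusion categories are defined over $\Qb$ \cite{ENO1}, so that we may work over $\Qb$ and extend scalars to $\Qb_\ell$. We put $\G=\mathrm{Gal}(\Qb/\Q)$, we denote complex conjugation by $\iota\in\G$, and we set $\bs=\iota\sigma\iota$. In a group $A$, the conjugacy class and the centralizer of $x$ are $x^A$ and $C(x)$. Simple groups are finite and non-abelian.

\section{Nichols algebras in braided fusion categories}

\begin{claim}
Let $V$ be an object of a braided fusion category $(\Y,c)$. The \emph{Nichols algebra} $\B(V)=\bigoplus_{n}B_n$ is the graded Hopf algebra in which $B_n$ is the image of the quantum symmetrizer of $V^{\ot n}$. Thus $B_0=\one$ and $B_1=V$, and the multiplication $\mu:V\ot V\to B_2$ has kernel $\mathrm{Ker}(\Id+c_{V,V})$. We call $\B(V)$ \emph{finite} if $B_n=0$ for large $n$.
\end{claim}

\begin{claim}\label{cl: wgt}
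We need three facts on weakly group-theoretical fusion categories.

(a) They include the categories $\mathrm{Vec}_G^\omega$, and they are closed under centres, Deligne products, fusion subcategories, equivariantization and de-equivariantization \cite[Proposition 4.1]{ENO2}.

(b) They are weakly integral, hence spherical \cite[Propositions 8.23, 8.24]{ENO1}.

(c) If such a category is braided, every braid group acts on the tensor powers of every object through a finite group \cite{GN}.
\end{claim}

\begin{claim}\label{cl: support}
Let $G$ be a finite group. We say that $\Y$ \emph{lies over} $G$ if it is given as the equivariantization $\mathcal{B}^G$ of a faithfully graded braided $G$-crossed fusion category $\mathcal{B}=\bigoplus_{g\in G}\mathcal{B}_g$. A non-degenerate $\Y$ lies over $G$ whenever it contains $\mathrm{Rep}\,G$ as a Tannakian subcategory \cite[Section 4.4]{DGNO}. The basic example is the centre of $\mathrm{Vec}_G^\omega$, that is, the category of $\omega$-twisted Yetter--Drinfeld modules over $G$.

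An object of $\Y$ decomposes in $\mathcal{B}$ as $V=\bigoplus_g V_g$, and the braiding maps $V_g\ot V'_h$ onto $V'_{ghg^{-1}}\ot V_g$. We put $\supp V=\{g\mid V_g\neq0\}$. If $V$ is simple, this is a conjugacy class.
\end{claim}

\begin{lemma}\label{lem: restriction}
Let $\Y$ be weakly group-theoretical and lie over $G$. Let $\B(V)$ be finite, let $x\in\supp V$, and let $G_1$ be a subgroup containing $x$. Then some weakly group-theoretical category over $G_1$ has a simple object $V_1$ such that $\supp V_1=x^{G_1}$ and $\B(V_1)$ is finite.
\end{lemma}

\begin{proof}
Take the $G_1$-equivariantization of $\bigoplus_{g\in G_1}\mathcal{B}_g$, and a simple subobject $V_1$ of $\bigoplus_{g\in x^{G_1}}V_g$. In $\mathcal{B}$, the inclusion $V_1^{\ot n}\subseteq V^{\ot n}$ commutes with the braid group. Hence the symmetrizer vanishes on $V_1^{\ot n}$ whenever it vanishes on $V^{\ot n}$.
\end{proof}

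\begin{claim}\label{cl: YD}
Assume that $B=\B(V)$ is finite. The Yetter--Drinfeld modules over $B$ in $\Y$ form a finite braided tensor category $\Z$, see \cite{Be,Sh}. In particular $\Z$ is rigid. Its braiding is
\begin{equation}\label{formula: braiding}
c^{\Z}_{X,Y}=(\mathrm{action}_Y\ot X)\circ(B\ot c_{X,Y})\circ(\mathrm{coaction}_X\ot Y).
\end{equation}
A $\mathbb{Z}$-graded module $X$ has a lowest component $X_\low\in\Y$. One has $(X\ot Y)_\low=X_\low\ot Y_\low$, and $c^\Z$ restricts to $c$ on it. We use two kinds of graded modules.

(a) For $\lambda\in\Y$, the \emph{Verma module} $M(\lambda)$ is $B\ot\lambda$ with the regular action and with the unique compatible coaction which is trivial on $\lambda$. It is functorial in $\lambda$. For every graded $X$, the action gives a morphism $M(X_\low)\to X$ which is the identity on $X_\low$.

(b) The module $\A$ is $B$ with the adjoint action and the regular coaction. It contains the unit object $\one=B_0$. We put $\A'=\A/\one$, so that $\A'_\low=V$, in degree $1$.
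\end{claim}

\section{Hurwitz curves}

\begin{claim}\label{cl: Gamma}
Let $s_1,s_2$ be the generators of the braid group on three strands. The elements $a=s_1$ and $b=s_2^2$ generate the group
\[
\Gamma=\langle a,b\mid abab=baba\rangle ,
\]
in which the full twist $\zeta=(ab)^2$ is central. The pure braid group is $F_2\times\langle\zeta\rangle$, where $F_2$ is free on $a^2$ and $b$. We identify $F_2$ with the fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$, so that $a^2$ and $b$ are loops around $0$ and $1$. It has index two in $\bG=\Gamma/\langle\zeta\rangle$, which is the orbifold fundamental group of the quotient of this curve by the involution fixing $0$ and exchanging $1$ and $\infty$. So a finite transitive $\bG$-set defines a cover of $\mathbb{P}^1$ with local monodromies $a$, $b$ and $ab$ at three points.
\end{claim}

\begin{definition}
Let $A$ be a finite group, let $X$ be the class of an element $x_*$ of $A$, and put $\T=X\times X\times A$. For $t=(x,y,h)\in\T$ we write
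\[
u=xy,\qquad k=yh,\qquad g=xyh .
\]
The group $\Gamma$ acts on $\T$ by
\[
a\cdot t=(xyx^{-1},x,h),\qquad b\cdot t=(x,kyk^{-1},khk^{-1}).
\]
This action commutes with simultaneous conjugation, and $\zeta$ conjugates $t$ by $g$. Hence $\bG$ acts on $\T/A$. The smooth projective curves defined by its orbits are the \emph{Hurwitz curves} of the pair $(A,x_*)$. We call the pair \emph{hyperbolic} if one of them has genus at least two.

A \emph{section} of $(A,x_*)$ is a pair $(A_1/N,x_*N)$, where $x_*\in A_1\leq A$ and $N$ is normal in $A_1$. A section of a section is a section.
\end{definition}

\begin{claim}\label{cl: quotient}
Every Hurwitz curve of $(A/N,x_*N)$ is covered by a Hurwitz curve of $(A,x_*)$, because triples can be lifted. Thus a pair with a hyperbolic quotient is hyperbolic.
\end{claim}

For $\gamma\in\Gamma$, let $w_\gamma(t)$ be the least $j\geq1$ such that $\gamma^j\cdot t$ is conjugate to $t$.

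\begin{lemma}\label{lem: average}
Let $\T_0\subseteq\T$ be stable under $\Gamma$ and $A$. If
\[
\sum_{t\in\T_0}\Big(1-\frac1{w_a(t)}-\frac1{w_b(t)}-\frac1{w_{ab}(t)}\Big)>0,
\]
then the pair is hyperbolic.
\end{lemma}

\begin{proof}
By the Riemann--Hurwitz formula, the sum of the same terms over a $\bG$-orbit in $\T/A$ is $2\,\mathrm{genus}-2$. The size of an $A$-orbit is constant along a $\bG$-orbit. So the given sum is a combination of these numbers with positive coefficients.
\end{proof}

\begin{lemma}\label{lem: widths}
Let $t=(x,y,h)\in\T$.

1) If $w_b(t)$ divides $j$, there is $z\in C(x)\cap C(k)$ with $z^{-1}k^j\in C(y)\cap C(k)$.

2) If $w_a(t)\leq2$, there is $z\in C(h)\cap C(u)$ with $z^{-1}u\in C(x)\cap C(y)$. If $w_a(t)=1$, there is $z\in C(h)\cap C(u)$ with $x=zyz^{-1}$.

3) One has $w_{ab}(t)\leq 2$. If $w_{ab}(t)=1$, there is $v\in yC(h)$ such that $x=vyv^{-1}$ and $g^{-1}v^2$ commutes with $x$, $y$ and $h$.
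\end{lemma}

\begin{proof}
The element $b^j$ conjugates $y,h$ by $k^j$, and $a^2$ conjugates $x,y$ by $u$. This gives 1) and 2). The last two entries of $ab\cdot t$ are $x$ and $yhy^{-1}$. If $ab\cdot t=vtv^{-1}$, then $v^2tv^{-2}=\zeta\cdot t=gtg^{-1}$. This gives 3).
\end{proof}

\section{The Galois action on braided tensor categories}

\begin{claim}\label{cl: GT}
We recall some results from \cite[Section 4]{Dr} and \cite{Ih}. Let $\chi$ be the cyclotomic character. The tangential base point at $0$ gives an action of $\G$ on the profinite group $\widehat F_2$, of the form
\[
\sigma(a^2)=(a^2)^{\chi(\sigma)},\qquad \sigma(b)=f_\sigma(a^2,b)^{-1}\,b^{\chi(\sigma)}\,f_\sigma(a^2,b).
\]
Here $f_\sigma$ lies in the closed commutator subgroup and depends continuously on $\sigma$. The element $\iota$ inverts $a^2$ and $b$. One has
\begin{equation}\label{formula: f}
f_\sigma(\alpha,\beta)f_\sigma(\beta,\alpha)=1,\qquad f_{\bs}(\alpha,\beta)=f_\sigma(\alpha^{-1},\beta^{-1}).
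\end{equation}

Let $\Z$ be a strict finite braided tensor category over $\Qb$ with projective generator $P$, and let $T_{X,Y}$ denote the double braiding. The pure braid groups on three and four strands are finitely generated. Hence, for a suitable prime $\ell$, they act on $P^{\ot3}$ and $P^{\ot4}$ through relatively compact subgroups of the automorphism groups over $\Qb_\ell$. We fix such an $\ell$ and extend scalars. By naturality, the profinite completions of these groups act continuously on all products of three or four objects.

Drinfeld's construction now gives, for each $\sigma\in\G$, a braided monoidal category $\Z_\sigma$. It has the same underlying category, tensor functor and unit constraints as $\Z$. Its associativity constraint $(X\ot Y)\ot Z\to X\ot(Y\ot Z)$ and its braiding are
\[
\Phi_\sigma=f_\sigma(T_{X,Y}\ot Z,\;X\ot T_{Y,Z}),\qquad c_\sigma=c^\Z\circ T^{(\chi(\sigma)-1)/2}.
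\]
\end{claim}

\begin{theorem}\label{teo: Galois}
Let $\Z$ be as in \ref{cl: GT}. For all $\sigma$ in an open subgroup of $\G$, there is a natural automorphism $F_{X,Y}$ of $X\ot Y$ such that:

1) $F_{\one,X}=F_{X,\one}=\Id$, and $F$ commutes with $c_\sigma=c_{\bs}$;

2) $(X\ot F_{Y,Z})\,F_{X,Y\ot Z}\,\Phi_\sigma=\Phi_{\bs}\,(F_{X,Y}\ot Z)\,F_{X\ot Y,Z}$;

3) $F_{X,Y}$ tends to the identity when $\sigma$ tends to $1$.

\noindent Thus the identity functor is a braided equivalence between $\Z_\sigma$ and $\Z_{\bs}$. Moreover, $J=(F_{X,Y}\ot Z)F_{X\ot Y,Z}$ satisfies
\begin{equation}\label{formula: J}
J\zeta=\zeta J,\qquad J\,\sigma(\gamma)=\bs(\gamma)\,J\quad\text{for every }\gamma\in\widehat F_2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $(X^*,\mathrm{ev}_X,\mathrm{coev}_X)$ be a left dual of $X$ in $\Z$. We first show that $X^*$ remains a dual in $\Z_\sigma$. The composite
\[
\nu_X=(X\ot\mathrm{ev}_X)\,\Phi_\sigma\,(\mathrm{coev}_X\ot X)
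\]
is natural in $X$. If $\sigma$ is close to $1$, then $\nu_P$ is close to the identity, so that every $\nu_X$ is invertible. Replace $\mathrm{coev}_X$ by $(\nu_X^{-1}\ot X^*)\mathrm{coev}_X$. The first zigzag identity then holds in $\Z_\sigma$, and this forces the second zigzag composite to be idempotent. That composite is natural in $X$ and close to the identity for $X=P$, so it is the identity.

The evaluation has not been changed, and it determines the transposes of morphisms. Therefore $\Z$ and $\Z_\sigma$ have the same duality functor.

In a rigid braided category with constraints $\Phi$ and $c$, the canonical isomorphisms $\varphi_{X,Y}:Y^*\ot X^*\to(X\ot Y)^*$ satisfy
\begin{gather*}
(\Phi_{X,Y,Z})^*\,\varphi_{X,Y\ot Z}\,(\varphi_{Y,Z}\ot X^*)=\varphi_{X\ot Y,Z}\,(Z^*\ot\varphi_{X,Y})\,\Phi_{Z^*,Y^*,X^*},\\
(c_{X,Y})^*\,\varphi_{Y,X}=\varphi_{X,Y}\,c_{X^*,Y^*},
\end{gather*}
see \cite[Sections 2.10 and 8.9]{EGNO}. We use the isomorphisms of $\Z$ as identifications. Those of $\Z_\sigma$ are then the transposes of natural automorphisms $F_{X,Y}$, and $F_{\one,X}=F_{X,\one}=\Id$. They are composites of evaluations, coevaluations, $\Phi_\sigma^{\pm1}$ and $\nu^{-1}$, which gives 3).

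The braiding $c_\sigma$ of $X^*\ot Y^*$ is the transpose of that of $X\ot Y$. So the second identity, written in $\Z_\sigma$, gives 1).

Put $\alpha=T_{X,Y}\ot Z$ and $\beta=X\ot T_{Y,Z}$. Transposition reverses products. Hence, by (\ref{formula: f}), the constraint $\Phi_\sigma$ on $Z^*\ot Y^*\ot X^*$ is
\[
f_\sigma(\beta^*,\alpha^*)=\big(f_\sigma(\beta^{-1},\alpha^{-1})^{-1}\big)^*=f_\sigma(\alpha^{-1},\beta^{-1})^*=(\Phi_{\bs})^* .
\]
So the first identity, written in $\Z_\sigma$, is the transpose of 2).

By 1), $F$ commutes with $T^{\chi(\sigma)}$, hence with $T$. By naturality, $J$ then commutes with $\alpha$ and with $T_{X\ot Y,Z}$, hence with their product $\zeta$. Similarly, $J'=(X\ot F_{Y,Z})F_{X,Y\ot Z}$ commutes with $\beta$. Since $J'\Phi_\sigma=\Phi_{\bs}J$, we get
\[
J\,\Phi_\sigma^{-1}\beta^{\chi(\sigma)}\Phi_\sigma=\Phi_{\bs}^{-1}\beta^{\chi(\sigma)}\Phi_{\bs}\,J .
\]
This proves (\ref{formula: J}) for $\gamma=a^2$ and $\gamma=b$, hence for all $\gamma$.
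\end{proof}

Now let $\Z$ be as in \ref{cl: YD}. On graded modules, the morphisms used to define $F$ are homogeneous, so $F$ and $J$ preserve degrees.

\begin{lemma}\label{lem: scalar}
Assume that $\Y$ is weakly group-theoretical. For all $\sigma$ in an open subgroup of $\G$, the following holds. If $X,Y,Z$ are graded modules with simple lowest components and $W\in\Y$ is simple, then $J$ acts on $\Hom(W,X_\low\ot Y_\low\ot Z_\low)$ by a scalar.
\end{lemma}

\begin{proof}
For $\lambda,\lambda'\in\Y$, let $K_{\lambda,\lambda'}$ be the restriction of $F_{M(\lambda),M(\lambda')}$ to $\lambda\ot\lambda'$. By \ref{cl: YD}(a) and naturality, $F_{X,Y}$ restricts to $K_{X_\low,Y_\low}$ for all graded $X,Y$.

By \ref{cl: wgt}(c), the constraints $\Phi_\sigma$ and $\Phi_{\bs}$ are trivial on lowest components when $\sigma$ is close to $1$. Then Theorem \ref{teo: Galois} gives
\[
(\lambda\ot K_{\lambda',\lambda''})K_{\lambda,\lambda'\ot\lambda''}=(K_{\lambda,\lambda'}\ot\lambda'')K_{\lambda\ot\lambda',\lambda''}.
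\]
On each side the two factors commute, by naturality. As $\Y$ has finitely many simple objects, $K$ is uniformly close to the identity. Its $\ell$-adic logarithm is therefore a Davydov--Yetter $2$-cocycle of $\Y$. Such a cocycle is a coboundary \cite[Theorem 2.27]{ENO1}. So there is a natural endomorphism $d$ of the identity functor such that
\[
\log K_{\lambda,\lambda'}=d_\lambda\ot\lambda'+\lambda\ot d_{\lambda'}-d_{\lambda\ot\lambda'}.
\]
Hence $\log J$ acts on the given space by the scalar $d_{X_\low}+d_{Y_\low}+d_{Z_\low}-d_W$.
\end{proof}

\section{Main results}

\begin{claim}\label{cl: complex}
Let $V,\lambda,W$ be simple objects of $\Y$, with $\B(V)$ finite, and put $M=M(\lambda)$. Tensor the square of $0\to\one\to\A\to\A'\to0$ with $M$. We get an exact sequence in $\Z$:
\[
0\to M\to\A\ot\A\ot M\to(\A'\ot\A\ot M)\oplus(\A\ot\A'\ot M)\to\A'\ot\A'\ot M\to0 .
\]
The group $\Gamma$ acts on it through the braiding of $\Z$. The action on $M$ is trivial, $a$ exchanges the two summands of the third term, and $a$ acts on the last term with an additional sign. Taking the components of degree two and applying $\Hom(W,-)$, we obtain an exact sequence of $\Gamma$-modules
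\begin{equation}\label{sequence K}
0\to N\to K^0\to K^1\to L\to0 .
\end{equation}
Here $N=\Hom(W,B_2\ot\lambda)$ is a trivial module. On $L=\Hom(W,V\ot V\ot\lambda)$, the element $a$ acts by $-c_{V,V}\ot\lambda$ and $b$ acts by $V\ot c_{\lambda,V}c_{V,\lambda}$. The sequence defines a connecting homomorphism
\[
\partial:H_2(\Gamma,L)\to H_0(\Gamma,N)=N .
\]
\end{claim}

\begin{proposition}\label{pro: kernel}
Assume that $\zeta$ acts trivially on $L$. Then the kernel of $\partial$ is the image of $H_2(\langle a,\zeta\rangle,L)$.
\end{proposition}

\begin{proof}
In the group ring of the free group on $a,b$ one has
\begin{gather*}
abab-baba=(a-1)r_a+(b-1)r_b,\\
r_a=bab+b-ba-1,\qquad r_b=ab+1-aba-a .
\end{gather*}
The presentation of $\Gamma$ has one relator, which is not a proper power, so it is aspherical. Thus $H_2(\Gamma,L)=\{\xi\in L\mid r_a\xi=r_b\xi=0\}$. To compute $\partial\xi$, we lift $\xi$ to $\widetilde\xi\in K^1$, and we lift $r_a\widetilde\xi$ and $r_b\widetilde\xi$ to $\eta_a,\eta_b\in K^0$. Then
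\[
\partial\xi=(a-1)\eta_a+(b-1)\eta_b .
\]

We label components by the degrees $(i,j,l)$ of the three tensor factors. Thus $N$ is the component $(0,0,2)$. The components $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$ are copies of $L$. Choose $\widetilde\xi=\xi$ in the component $(1,1,0)$ of the first summand, and choose $\eta_a,\eta_b$ with zero component in $N$. Since the elements of $B_1$ are primitive, (\ref{formula: braiding}) gives the following.

(i) The element $b$ preserves $i$. Its matrix entry from $(i,1,l)$ to $(i,0,l+1)$ is the action $V\ot M_l\to M_{l+1}$.

(ii) The element $a$ preserves $l$. It maps $(1,0,1)$ identically onto $(0,1,1)$, and it maps $(1,1,0)$ into the sum of $(1,1,0)$ and $(2,0,0)$.

By (ii), $(a-1)\eta_a$ has zero component in $N$. By (i), only the components $(0,1,1)$ and $(0,2,0)$ of $\eta_b$ contribute to the component of $(b-1)\eta_b$ in $N$. These can be read in the second summand of $r_b\widetilde\xi$, which is $a(b-1)\widetilde\xi$. By (i), $(b-1)\widetilde\xi$ is the sum of $\xi$ in $(1,0,1)$ and of an element of $(1,1,0)$. By (ii), $\eta_b$ has therefore $\xi$ in $(0,1,1)$ and $0$ in $(0,2,0)$. Using (i) once more, we obtain
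\[
\partial\xi=(\mu\ot\lambda)\circ\xi .
\]
As $\mathrm{Ker}\,\mu=\mathrm{Ker}(\Id+c_{V,V})$, the kernel of $\partial$ consists of the cycles fixed by $a$.

Finally, $H_2(\langle a,\zeta\rangle,L)=L^a$. The identity $a\zeta-\zeta a=a(abab-baba)$ shows that its map to $H_2(\Gamma,L)\subseteq L$ is the inclusion, up to sign.
\end{proof}

\begin{theorem}\label{teo: genus}
Let $\Y$ be a braided fusion category and let $V\in\Y$. Assume that

1) $\Y$ is weakly group-theoretical and lies over a finite group $G$;

2) $\B(V)$ is finite.

\noindent Then, for every $x\in\supp V$, all the Hurwitz curves of all the sections of $(G,x)$ have genus at most one.
\end{theorem}

\begin{proof}
By Lemma \ref{lem: restriction} and \ref{cl: quotient}, it is enough to treat the pair $(G,x)$ itself, with $V$ simple. Suppose that the orbit of some $t\in\T/G$ defines a curve $Y_t$ of genus at least two.

\emph{Choice of $\lambda$ and $W$.} Let $\lambda$ be a simple object whose support contains the third entry of $t$. For $t'\in\T/G$, the sum of the objects $V_{x'}\ot V_{y'}\ot\lambda_{h'}$ over $(x',y',h')\in t'$ is a direct summand of $V\ot V\ot\lambda$ in $\Y$. By \ref{cl: support}, $\Gamma$ permutes these summands as it permutes $\T/G$. Let $W$ be a simple subobject of the summand indexed by $t$. Then $L=\bigoplus_{t'}L_{t'}$, with $L_t\neq0$.

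By \ref{cl: wgt}, $\zeta$ acts on $L$ by a root of unity. We may assume that it acts trivially. Indeed, let $s$ be a root of unity of order $n$. Among the Yetter--Drinfeld modules over $\mathbb{Z}/n$ there are invertible objects $\delta,\varepsilon$ such that $c_{\delta,\delta}=1$ and $c_{\varepsilon,\delta}c_{\delta,\varepsilon}=s$. Replace $\Y$ by its Deligne product with this category, and $V,\lambda,W$ by $V\boxtimes\delta$, $\lambda\boxtimes\varepsilon$ and $W\boxtimes(\delta\ot\delta\ot\varepsilon)$. The Nichols algebra remains finite, and $L$ and its decomposition are unchanged. The action of $b$ is multiplied by $s$, so that of $\zeta$ is multiplied by $s^2$.

\emph{The curve $Y$.} Let $\Pi$ be the intersection of all the subgroups of $F_2$ of index at most $n'$. For large $n'$ it acts trivially on $L$ and on $\T/G$. Put $\Delta=\bG/\Pi$. The closure $\widehat\Pi$ is characteristic in $\widehat F_2$, hence stable under $\G$. It therefore defines a cover of $\mathbb{P}^1\setminus\{0,1,\infty\}$ over $\Q$. Let $Y$ be its smooth compactification. The group $\Delta$ acts on $Y_{\Qb}$, and $H^1(Y,\Qb_\ell)$ is the Galois module of continuous homomorphisms $\widehat\Pi\to\Qb_\ell$ which kill the loops around the cusps.

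Let $e\in\Qb[\Delta]$ be the sum of the primitive central idempotents which act non-trivially on $L$. If $\Delta_t$ is the stabilizer of $t$, then $Y_t=Y/\Delta_t$, and $L$ contains the representation induced from $L_t$. By the Chevalley--Weil formula, every irreducible representation $\rho$ of $\Delta_t$ occurs in $H^0(Y,\Omega^1)$ with multiplicity at least $(\mathrm{genus}(Y_t)-1)\dim\rho>0$. By duality it also occurs in $H^1(Y,\mathcal{O})$. By Frobenius reciprocity, $e$ and all its Galois conjugates act non-trivially on both spaces.

\emph{The symmetry.} Let $\gamma\in\widehat\Pi$ and $\xi\in L$. In (\ref{sequence K}), lift $\xi$ to $\widetilde\xi\in K^1$, and lift $(\gamma-1)\widetilde\xi$ and $(\zeta-1)\widetilde\xi$ to $\eta_\gamma,\eta_\zeta\in K^0$. Put
\[
\psi(\gamma,\xi)=(\zeta-1)\eta_\gamma-(\gamma-1)\eta_\zeta\in N .
\]
This is independent of the lifts, linear in $\xi$ and continuous in $\gamma$. For $\gamma\in\Pi$ it is the connecting homomorphism of the commuting pair $(\gamma,\zeta)$. In other words, $\psi$ is the composite
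\[
H_1(\Pi)\ot L=H_2(\Pi\times\langle\zeta\rangle,L)\longrightarrow H_2(\Gamma,L)\overset{\partial}{\longrightarrow}N .
\]
Since $\Delta$ is finite, the first arrow is the projection onto the $\Delta$-coinvariants. By Proposition \ref{pro: kernel}, the kernel of $\partial$ is spanned by images of elements $\gamma_0\ot\xi$, where $\gamma_0\in\Pi$ is a power of $a^2$, hence a loop around a cusp. Consequently every $\Delta$-invariant linear form $\theta$ on $H_1(Y)\ot L$ factors through $\psi$.

Let $\sigma$ be close to $1$. By naturality, the automorphisms $J$ of Theorem \ref{teo: Galois} form an automorphism of the sequence (\ref{sequence K}). It is the identity on $N$. By Lemma \ref{lem: scalar}, it is a scalar $\kappa$ on $L$. Applying $J$ to the definition of $\psi(\sigma(\gamma),\xi)$ and using (\ref{formula: J}), we get
\[
\psi(\sigma(\gamma),\xi)=\kappa\,\psi(\bs(\gamma),\xi).
\]
The same relation follows for every $\theta$. Now the classes $\theta(-,\xi)$ span $eH^1(Y,\Qb_\ell)$. So, on this space, $\sigma$ and $\bs$ differ by a scalar for all $\sigma$ in an open subgroup of $\G$. This contradicts Proposition \ref{pro: Faltings}.
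\end{proof}

\begin{theorem}\label{teo: collapse}
There is an absolute constant $n_0$ with the following property. Let $\Y$ be a weakly group-theoretical braided fusion category over $G$, let $V\in\Y$ and let $x\in\supp V$. Assume that $(G,x)$ has a section $(S,x')$ such that

1) $S$ is simple and $|S|>n_0$;

2) $x'\neq1$.

\noindent Then $\B(V)$ is infinite.
\end{theorem}

\begin{proof}
By Theorem \ref{teo: hyperbolic}, the pair $(S,x')$ has a hyperbolic section. Apply Theorem \ref{teo: genus}.
\end{proof}

\begin{corollary}\label{coro: pointed}
Let $S$ be a simple group with $|S|>n_0$ and let $\omega$ be any $3$-cocycle on $S$. Then every non-zero $\omega$-twisted Yetter--Drinfeld module over $S$ has an infinite dimensional Nichols algebra. Every pointed finite tensor category whose group of invertible objects is $S$ is semisimple.
\end{corollary}

\begin{proof}
If $\B(V)$ is finite, then $\supp V\subseteq\{1\}$ by Theorem \ref{teo: collapse}. So $V$ is a representation of $S$ braided by the flip, and $\B(V)$ is its symmetric algebra. Hence $V=0$.

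A pointed finite tensor category is the category of comodules over a finite dimensional coquasi-Hopf algebra $A$, whose coradical $D$ is a group algebra with a $3$-cocycle. By \cite{AP}, $\mathrm{gr}\,A$ is the bosonization of a graded bialgebra $R$ in the category of twisted Yetter--Drinfeld modules, and $R_1$ is the object of coinvariants of $(D\wedge_A D)/D$. The subalgebra generated by $R_1$ is $\B(R_1)$. Hence $R_1=0$, that is, $D\wedge_AD=D$. Thus $A=D$.
\end{proof}

\begin{corollary}\label{coro: Hopf}
Let $A$ be a finite dimensional Hopf algebra whose coradical $D$ is a Hopf subalgebra. Assume that the category of $D$-comodules is Morita equivalent to $\mathrm{Vec}_S^\omega$, where $S$ is simple and $|S|>n_0$. Then $A=D$.
\end{corollary}

\begin{proof}
The category ${}^D_D\mathcal{YD}$ is braided equivalent to the centre of $\mathrm{Vec}_S^\omega$. So it has no non-zero object with a finite Nichols algebra. We conclude as above, using \cite{AS}.
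\end{proof}

\begin{examples}
$\bullet$ Corollary \ref{coro: Hopf} applies to all the Drinfeld twists of $\mathbb{C}S$ and to their duals. It also applies to all the abelian extensions attached to an exact factorization of $S$, see \cite{Na}.

$\bullet$ Let $X$ be the class of transpositions in $\mathbb{S}_n$, where $n$ is an odd prime, and consider the triples in which $h$ and $g$ are $n$-cycles. They form $n(n^2-1)/12$ classes. From the first paragraph of the proof of Lemma \ref{lem: cycles} one sees that $ab$ has no fixed class, that $b$ has $\frac{n-1}2$ cycles, and that $a$ has $\frac{n-1}2+\frac1n\binom n3+\frac1n\binom n4$ cycles. The sum of the numbers $2\,\mathrm{genus}-2$ is therefore $(n-1)(n-11)/12$. It is negative for $n=5$, in agreement with the finite dimension of the Fomin--Kirillov algebra of $\mathbb{S}_5$. It is positive for $n=13$. So the transpositions of $\mathbb{S}_n$, $n\geq13$, support no finite Nichols algebra, for any $3$-cocycle.
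\end{examples}

\appendix

\section{Complex conjugation and the cohomology of curves}

\begin{proposition}\label{pro: Faltings}
Let $Y$ be a smooth, projective, geometrically connected curve over $\Q$, and let $\Delta$ be a finite group acting on $Y_{\Qb}$. Let $e\in\Qb[\Delta]$ be a central idempotent. Assume that all the Galois conjugates of $e$ act non-trivially on $H^0(Y,\Omega^1)$ and on $H^1(Y,\mathcal{O})$. Then there is no open subgroup $U$ of $\G$ such that, for every $\sigma\in U$, the actions of $\sigma$ and $\bs$ on $E=eH^1(Y,\Qb_\ell)$ differ by a scalar.
\end{proposition}

\begin{proof}
Suppose that $\sigma=\kappa(\sigma)\bs$ on $E$ for all $\sigma\in U$. We may assume that $U$ is normal and commutes with $\Delta$. Then $\kappa$ is a continuous character of $U$, and $\iota$ induces an isomorphism of $U$-modules
\[
E\ot\kappa^{-1}\simeq\iota E\subseteq H^1(Y,\Qb_\ell).
\]
Fix a place above $\ell$ and an embedding of the coefficient field. By \cite{Ta}, $H^1(Y,\Qb_\ell)$ is a Hodge--Tate module with two consecutive weights, whose weight spaces are given functorially by $H^1(Y,\mathcal{O})$ and $H^0(Y,\Omega^1)$. By the assumption on $e$, both weights occur in $E$. The character $\kappa$ is Hodge--Tate, being a submodule of $E\ot(\iota E)^*$. Since twisting $E$ by $\kappa^{-1}$ produces no new weight, $\kappa$ has weight zero.

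This holds for all the places above $\ell$ and all the embeddings. So $\kappa$ has finite image on the inertia groups at these places, and it has finite order by class field theory, see \cite[Chapter III]{Se}. After shrinking $U$, we have $\kappa=1$.

Now the operator $\iota e$ on $H^1(Y,\Qb_\ell)$ commutes with $U$. By the theorem of Faltings \cite{Fa}, it is a linear combination of endomorphisms of the Jacobian of $Y$. Identify $\Qb_\ell$ with $\mathbb{C}$ and pass to singular cohomology. Then $\iota e$ and $e$ preserve $H^{1,0}$ and $H^{0,1}$. But $\iota$ is induced by an antiholomorphic involution of $Y(\mathbb{C})$, so it exchanges these two spaces. Hence $e$ acts as zero, a contradiction.
\end{proof}

\section{Technical results to prove Theorem \ref{teo: collapse}}

We keep the notation $u=xy$, $k=yh$, $g=xyh$. We use the classification of finite simple groups and the following results.

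(R1) For fixed $j\geq 1$, the proportion of elements $k$ of a simple group $S$ with $k^j=1$ tends to $0$ as $|S|\to\infty$ \cite{DPSS}.

(R2) Let $A$ be almost simple, with socle of Lie type over $\mathbb{F}_q$. In a faithful primitive action of $A$, a non-trivial element fixes a proportion $O(q^{-1/2})$ of the points \cite{LSa}. If the rank is bounded, $A$ has $O(\log q)$ classes of maximal subgroups \cite{LMS}.

(R3) Let $S$ be a classical group with natural module of dimension $n$, and let $z\neq1$ be a projective isometry (any element of $\mathrm{PGL}_n(q)$ in the linear case). Then $|z^S|\geq q^{2n-c_0}$ in the linear and unitary cases, and $|z^S|\geq q^{n-c_0}$ otherwise, for an absolute constant $c_0$ \cite[Section 3]{LSh}.

(R4) For odd $l$, the product of two random $l$-cycles of $\mathbb{S}_l$ is an $l$-cycle with probability $2/(l+1)$ \cite{Bo}.

\begin{lemma}\label{lem: almost simple}
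Consider a sequence of pairs $(A,x_*)$, where $x_*\neq1$ and $A=S\langle x_*\rangle$ is almost simple with socle $S$, and $|S|\to\infty$. Put $m(A)=\min_{z\neq1}|z^S|$. Assume that one of the following holds:

(a) $|C(x_*)|/m(A)\to0$;

(b) $S$ is of Lie type and of bounded rank.

\noindent Then all but finitely many of these pairs are hyperbolic.
\end{lemma}

\begin{proof}
Choose $t$ uniformly in $\T_0=\{t\mid yh\in S\}$. Then $k$ is uniform in $S$ and $h$ is uniform in $x_*^{-1}S$, and each of them is independent of $(x,y)$. We claim that, with probability tending to $1$,
\begin{equation}\label{formula: generic}
C(x)\cap C(k)=C(y)\cap C(k)=1\qquad\text{and}\qquad w_a(t)\geq3 .
\end{equation}

In case (a), a given $z\neq1$ commutes with $k$, or with $h$, with probability at most $1/m(A)$. This gives the first assertion. If $w_a(t)\leq2$, then by Lemma \ref{lem: widths} either $xy=yx$, or $h$ commutes with a non-trivial element of $uC(x)$. Each of these events has probability at most $|C(x_*)|/m(A)$.

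In case (b), let $z\neq1$, and let $z'$ be uniform in a coset of $S$ which, together with $z$, generates $A/S$. If $\langle z,z'\rangle\neq A$, then $z$ and $z'$ lie in a maximal subgroup $H$ not containing $S$. A given such $H$ contains $z'$ with probability $1/|A:H|$. So the probability that $\langle z,z'\rangle\neq A$ is at most the sum, over the classes of these $H$, of the proportion of points of $A/H$ fixed by $z$. By (R2) this tends to $0$, uniformly in $z$. Apply this to $(x,k)$, to $(y,k)$ and, when $u\neq1$, to $(u,h)$. By (R2), the probability that $xy=yx$ also tends to $0$. Together with Lemma \ref{lem: widths}, this proves the claim.

Assume (\ref{formula: generic}). If $w_b(t)$ divides $j$, then $k^j=1$ by Lemma \ref{lem: widths}. By (R1), the mean of $1/w_b$ therefore tends to $0$. If $w_{ab}(t)=1$, then $x=vyv^{-1}$ and $g=v^2$ for some $v\in A$, so that $t$ is determined by $(v,y)$. This has probability at most $|A:S|/|X|$, which tends to $0$ in both cases. Hence the mean of $1/w_a+1/w_b+1/w_{ab}$ is at most $\frac13+\frac12+o(1)$, and Lemma \ref{lem: average} applies.
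\end{proof}

\begin{lemma}\label{lem: affine}
Let $H$ be a finite group and let $x_*\in H$. Let $s$ have prime order $r$, not dividing $p|H|$, and let $E$ be a finite $\mathbb{F}_p[H\times\langle s\rangle]$-module. Assume that

1) $s$ fixes no non-zero vector of $E$;

2) $(x_0-1)(y_0-1)E\neq0$ for some conjugates $x_0,y_0$ of $x_*$ in $H$.

\noindent If $r$ is large enough in terms of $|H|$, then $(E\rtimes(H\times\langle s\rangle),x_*)$ is hyperbolic.
\end{lemma}

\begin{proof}
Take $\T_0=X\times X\times Es$. All the elements of $Es$ are conjugate, so we may fix $h=s$. Then $C(h)=H\times\langle s\rangle$. Write $x=(\xi,x_0)$ and $y=(\eta,y_0)$. Here $x_0,y_0$ are uniform in $x_*^H$, and $\xi,\eta$ are uniform in $(x_0-1)E$ and $(y_0-1)E$. These two spaces are non-zero and stable under $s$. By 1), every non-zero $s$-stable subspace has at least $r$ elements.

An element with non-trivial image in $\langle s\rangle$ has a power which is conjugate to $s$. Let $s'$ be this power for $k$. A conjugate of $s$ commutes with at most one element of each coset of $E$. So, outside an event of probability $O(1/r)$, the element $s$ commutes neither with $y$ nor with $u$, and $s'$ does not commute with $x$. Then the groups
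\[
C(h)\cap C(u),\qquad C(h)\cap C(y)=C(k)\cap C(y),\qquad C(k)\cap C(x)
\]
have trivial image in $\langle s\rangle$. We now apply Lemma \ref{lem: widths}.

By part 1), $r$ divides $w_b(t)$. If $w_a(t)=1$, then $x=zyz^{-1}$ for some $z\in H$. If $w_{ab}(t)=1$, then $x=vyv^{-1}$, where $v\in yC(h)$ and $v^2$ has image $s$; this leaves $|H|$ choices for $v$. Each of these two events has probability at most $|H|/r$.

If $w_a(t)=2$, then $zxz^{-1}=uxu^{-1}$ for some $z\in H$. The left side does not depend on $\eta$. The $E$-component of the right side is an affine function of $\eta$, with linear part $x_0(1-y_0x_0y_0^{-1})$. This map commutes with $s$, and it is non-zero on $(y_0-1)E$ when $(x_0-1)(y_0-1)E\neq0$. For such $x_0,y_0$, the event $w_a(t)=2$ has probability at most $|H|/r$. By 2), such pairs occur with probability at least $|H|^{-2}$.

Hence the mean of $1/w_a+1/w_b+1/w_{ab}$ is at most $1-\frac16|H|^{-2}+O(|H|/r)$, and Lemma \ref{lem: average} applies.
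\end{proof}

\begin{lemma}\label{lem: cycles}
Fix $m\geq2$, and let $x_*\in\mathbb{S}_n$ be an $m$-cycle. If $n$ is a large enough prime, then $(\mathbb{A}_n\langle x_*\rangle,x_*)$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $\T_0$ consist of the triples in which $h$ and $g$ are $n$-cycles. We may fix $h$. The non-trivial elements of $C(h)$ and $C(g)$ are $n$-cycles, so they commute with no non-trivial permutation having a fixed point. By Lemma \ref{lem: widths}, we get $w_b(t)=\mathrm{ord}(k)$. If $y\neq x^{\pm1}$, we also get $w_a(t)\geq2$, and $w_a(t)\geq3$ unless $x$ and $y$ commute. If $w_{ab}(t)=1$, then $v^2=g$, so $v\in yC(h)$ is an $n$-cycle. This is impossible for even $m$, by parity. For odd $m$ it happens for at most $n|X|$ pairs $(x,y)$.

Choose $(x,y)$ uniformly in $X\times X$. The pairs with $y=x^{\pm1}$ or $w_{ab}(t)=1$ have probability $o(1/n)$. The other pairs for which $g$ is an $n$-cycle contribute
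\[
\Big(\frac12-\frac1{w_a(t)}\Big)-\frac1{\mathrm{ord}(k)}
\]
to the sum of Lemma \ref{lem: average}. Observe that (R4) also gives the probability that the product of a random $l$-cycle of $\mathbb{S}_n$ with a fixed $n$-cycle is an $n$-cycle, because this depends only on two cyclic orders on the $l$ points.

The first term is non-negative. The supports of $x$ and $y$ meet in exactly one point with probability $(m^2+o(1))/n$. In that case $x$ and $y$ do not commute, and $xy$ is a uniform $(2m-1)$-cycle, so $g$ is an $n$-cycle with probability $1/m$. The first term therefore contributes at least $(m/6+o(1))/n$.

We turn to the second term. If $m$ is even, $k$ is never an $n$-cycle. If $m$ is odd, both $k$ and $g=xk$ are $n$-cycles with probability $4/(m+1)^2\leq1/4$. So these pairs contribute at most $1/(4n)$ in absolute value.

It remains to treat the pairs for which $k$ has at least two cycles. The support of $y$ cuts $h$ into $m$ arcs, and the cycles of $k$ are unions of arcs, according to a pattern which is independent of their lengths. In particular $\mathrm{ord}(k)\geq n/m$. Fix $\epsilon>0$ and $C>0$. If all the arcs have length at least $\epsilon n$ and $\mathrm{ord}(k)\leq Cn$, then the ratio of two cycle lengths belongs to a fixed finite set. This imposes one of finitely many non-trivial linear equations on the lengths of the arcs, and so it has probability $O(1/n)$. Some arc is shorter than $\epsilon n$ with probability $O(\epsilon)$. Letting $\epsilon\to0$ and $C\to\infty$, we see that these pairs contribute $o(1/n)$.

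Since $m/6>1/4$, the sum is positive for large $n$.
\end{proof}

\begin{theorem}\label{teo: hyperbolic}
If $S$ is a large enough simple group and $1\neq x\in S$, then $(S,x)$ has a hyperbolic section.
\end{theorem}

\begin{proof}
Suppose that there is a sequence of counterexamples with $|S|\to\infty$. We pass to subsequences freely. By Lemma \ref{lem: almost simple}(b), the groups are alternating, or classical of dimension tending to infinity.

\emph{Alternating groups.} If $x$ has a cycle of length $m\to\infty$, restrict to its support. We get a section $(\mathbb{A}_m\langle x\rangle,x)$ in which $|C(x)|=m$, while all non-trivial classes have at least $\binom m2$ elements. Lemma \ref{lem: almost simple}(a) applies.

Suppose that the cycle lengths are bounded. If $x$ has boundedly many non-trivial cycles, keep one of them and many fixed points, and apply Lemma \ref{lem: cycles}. Otherwise $x$ has $3r$ cycles of the same length $m\geq2$, where $r$ is a prime as large as we wish. Label their points by $(i,j,l)\in\mathbb{Z}/m\times\mathbb{Z}/3\times\mathbb{Z}/r$, so that $x$ shifts $i$. Let $s$ shift $l$. The $3$-cycles shifting $j$, for fixed $i$ and $l$, generate a group $E_0\simeq\mathbb{F}_3[\mathbb{Z}/m\times\mathbb{Z}/r]$. On $E=[E_0,s]$ we have $(x-1)^2\neq0$. So Lemma \ref{lem: affine} applies to a section, with $H=\mathbb{Z}/m$.

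\emph{Classical groups.} Let $U$ be the natural module, over $\mathbb{F}_q$ or over $\mathbb{F}_{q^2}$ in the unitary case. Let $\Omega(U)$ be the quasi-simple classical group. We allow $x$ to be any non-scalar isometry, and we work with $\Omega(U)\langle x\rangle$ modulo scalars. In the linear case the form is zero, and ``orthogonal sum'' means ``direct sum''.

Let $U'$ be an invariant subspace which is non-degenerate or totally singular, or let $U'=W^\perp/W$ with $W$ invariant and totally singular. Then $\Omega(U')\langle x\rangle$ modulo scalars is a section, where $\Omega(U')=\mathrm{SL}(U')$ if $U'$ is totally singular. Let $d$ be the degree of the minimal polynomial of $x$.

\emph{Case 1: $d$ is bounded.} An orthogonally indecomposable module is a sum of at most two cyclic modules \cite{Wa,Hu}. So $U$ is an orthogonal sum of invariant subspaces of dimension at most $2d$. Let $U'$ be a sum of boundedly many of them, of dimension at least $9$, on which $x$ is not scalar. If $q\to\infty$, apply Lemma \ref{lem: almost simple}(b) to $U'$.

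Let $q$ be bounded, and let $p$ be the characteristic. The remaining summands include $3r$ copies of the same module $U_0$, where $r$ is a prime as large as we wish. Write their sum as $U_0\ot\mathbb{F}_p^3\ot\mathbb{F}_p^r$, and let $s\in\Omega(U)$ shift the last factor. Choose $v,v'\in\mathbb{F}_p^3$ with $v\cdot v=v'\cdot v'=0$ and $v\cdot v'=1$. The subspaces $W=U_0\ot v\ot\mathbb{F}_p^r$ and $U_0\ot v'\ot\mathbb{F}_p^r$ are totally singular, paired with each other, and stable under $x$ and $s$. Hence $x$, $s$ and $\Omega(U')$ lie in a Levi subgroup of the stabilizer of $W$. The unipotent radical of this stabilizer has the section $\Hom(U',W)$.

Put $E=[\Hom(U',W),s]$, and let $H$ be the image of $\Omega(U')\langle x\rangle$ in $\mathrm{GL}(E)$. The order of $H$ is bounded independently of $r$, and $E\rtimes(H\times\langle s\rangle)$ is a section. The conjugates of $x$ in $H$ generate a group containing the image of $\Omega(U')$, which is not a $p$-group. If condition 2) of Lemma \ref{lem: affine} failed, they would generate a $p$-group. So that lemma applies.

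\emph{Case 2: $d\to\infty$.} In the linear case, let $U'$ be a cyclic subspace of dimension $d$. The centralizer of $x$ in $\mathrm{PGL}(U')$ has order at most $q^d$. By (R3), Lemma \ref{lem: almost simple}(a) applies.

In the other cases, let $W$ be a maximal invariant totally singular subspace. If the degree of the minimal polynomial of $x$ on $W$ is unbounded, we are back in the linear case. Otherwise this degree is unbounded on $W^\perp/W$. So we may assume that $U$ has no non-zero invariant totally singular subspace. If $U$ is orthogonal of characteristic two and $x$ fixes a non-singular vector $v$, we pass to the section $\mathrm{Sp}(v^\perp/\langle v\rangle)$ and repeat the argument. In all the remaining cases the minimal invariant subspaces are non-degenerate, so $U$ is an orthogonal sum of irreducible subspaces.

If their dimensions are bounded, then $q\to\infty$, because $d\to\infty$. Apply Lemma \ref{lem: almost simple}(b) to the sum of nine of them. Otherwise, let $U'$ be an irreducible summand whose dimension tends to infinity. By Schur's lemma, the isometries of $U'$ commuting with $x$ are elements of norm one in a field of order $|U'|$, with respect to a subfield of index two. So the projective centralizer of $x$ has order at most $q^2(|U'|^{1/2}+1)$. By (R3), Lemma \ref{lem: almost simple}(a) applies.

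In every case we have found a hyperbolic section, which is a contradiction.
\end{proof}

\end{document}
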